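\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{$C^0$-Symplectic Geometry of Hypersurfaces:\\ Ellipsoids, Stability and Contact Type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the boundary of an irrational ellipsoid need not be $C^0$-rigid, which answers a question of Buhovsky and Opshtein. Whenever two of the parameters have a Liouville ratio, a symplectic homeomorphism takes the ellipsoid to a smooth strictly convex domain whose boundary is not symplectomorphic to the original one. The same construction shows that stability of hypersurfaces is $C^0$-flexible. On the rigid side, we prove that in dimension four symplectic homeomorphisms preserve the contact type property, together with the periods of closed Reeb orbits.
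\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a smooth hypersurface in a symplectic manifold $(M,\omega)$. The kernel of $\omega|_\Sigma$ is a line field. Its integral curves, the \textit{characteristics}, form the \textit{characteristic foliation} $\mathcal F_\Sigma$. When $\Sigma$ is closed and $\mathcal F_\Sigma$ is directed by a vector field $X$, one says that $\Sigma$ is
\begin{enumerate}[label=(\roman*)]
\item of \textit{contact type} if $\omega|_\Sigma=d\alpha$ for a $1$-form $\alpha$ with $\alpha(X)$ nowhere zero,
\item \textit{stable} if there is a $1$-form $\lambda$ with $\lambda(X)$ nowhere zero and $\iota_Xd\lambda=0$.
\end{enumerate}
Two hypersurfaces are \textit{symplectomorphic} if a diffeomorphism between them matches the restricted symplectic forms. Such a diffeomorphism preserves the foliation and both properties.

A \textit{symplectic homeomorphism} $h:M\to M'$ is a homeomorphism which is the limit, uniformly on compact sets, of symplectic embeddings defined on an exhaustion of $M$. Opshtein \cite{Op09} proved that if $h(\Sigma)$ is smooth, then $h$ takes $\mathcal F_\Sigma$ to $\mathcal F_{h(\Sigma)}$. Humili\`ere, Leclercq and Seyfaddini \cite{HLS15} extended this to coisotropic submanifolds. Buhovsky and Opshtein asked whether a submanifold must be symplectomorphic to its smooth image \cite[Question $1'$]{BO16}. Consider the ellipsoids
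\[
E(a_1,\dots,a_n)=\Big\{z\in\C^n\ \Big|\ \sum_i\pi|z_i|^2/a_i\le1\Big\}.
\]
They observed that the answer is yes for $\partial E(a_1,a_2)$ when $a_1/a_2$ is rational, and asked whether this rigidity persists for irrational ellipsoids \cite[Remark 1.2]{BO16}. Our first theorem shows that it does not.

\begin{thm}\label{ThmEllipsoid}
Let $n\ge2$ and $E=E(a_1,\dots,a_n)$, where $a_1/a_2$ is a Liouville number. There is a compactly supported symplectic homeomorphism $h$ of $\C^n$, smooth away from $\partial E$, such that:
\begin{itemize}
\item[-] $h(E)$ is a smooth strictly convex domain, as $C^\infty$-close to $E$ as we wish;
\item[-] no $C^2$-diffeomorphism $\partial E\to h(\partial E)$ preserves the characteristic foliations.
\end{itemize}
In particular, $h(\partial E)$ is not symplectomorphic to $\partial E$.
\end{thm}

\begin{proof}
We deduce this from Proposition \ref{PropFlex} in Section \ref{SecEllipsoid}.
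\end{proof}

\noindent Liouville numbers form a dense $G_\delta$ set, so the theorem applies to a Baire generic ellipsoid in every dimension $2n\ge4$. We do not treat Diophantine ratios. Some arithmetic condition is to be expected for a perturbative construction, in view of the local rigidity of Diophantine rotations \cite{FK09}.

\begin{question}
Is $\partial E(a_1,a_2)$ rigid for some Diophantine ratio $a_1/a_2$?
\end{question}

\noindent Eliashberg and Hofer \cite{EH96} and Cieliebak \cite{Ci97} showed that the interior of a domain need not determine its boundary. Opshtein proved that it does for the ball in $\R^4$, provided that the symplectomorphism of interiors extends to a homeomorphism of the closures \cite[Theorem 2]{Op09}. For ellipsoids even this fails.

\begin{cor}
If $a_1/a_2$ is Liouville, there is a symplectomorphism from the interior of $E(a_1,a_2)$ onto the interior of a smooth strictly convex domain which extends to a homeomorphism of the closures, although the two boundaries are not symplectomorphic.
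\end{cor}

\noindent The construction uses the conjugation method of Anosov and Katok \cite{AK70}. This method was applied to Hamiltonian flows in \cite{Ka73}, and to a prescribed Liouville number in \cite{FS05}. Abbondandolo, Haug and Schlenk have also used it to produce exotic boundaries for open ellipsoids. Here the conjugacies converge uniformly and their supports shrink to the hypersurface, as in \cite{BO16}. The limit keeps the topological dynamics and destroys smooth first integrals.

Membrez and Opshtein ask more generally which classical invariants a submanifold shares with its smooth image \cite[Question 1]{MO21}. They prove rigidity of the area and Maslov classes for closed Lagrangians. For hypersurfaces in dimension four we decide the question for the properties (i) and (ii), and the two answers are opposite.

\begin{thm}\label{ThmStable}
Every symplectic $4$-manifold contains a stable hypersurface $\Sigma\cong\T^3$ and admits a compactly supported symplectic homeomorphism $h$ such that $h(\Sigma)$ is smooth and not stable.
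\end{thm}

\begin{proof}
Combine Claims \ref{ClaimStable} and \ref{ClaimUnstable}.
\end{proof}

\begin{thm}\label{ThmContact}
Let $h:(M,\omega)\to(M',\omega')$ be a symplectic homeomorphism of $4$-manifolds, and let $\Sigma\subset M$ be a closed hypersurface of contact type with $h(\Sigma)$ smooth. Then $h(\Sigma)$ is of contact type. Moreover, for every contact primitive $\alpha$ of $\omega|_\Sigma$ there is a contact primitive of $\omega'|_{h(\Sigma)}$ such that each closed Reeb orbit of $\alpha$ has the same period as its image.
\end{thm}

\begin{proof}
Combine Theorem \ref{ThmLeaves} and Proposition \ref{PropContact}.
\end{proof}

\noindent There are two steps in the proof of Theorem \ref{ThmContact}.
\begin{enumerate}
\item A smooth area-preserving map $f$ of a disc has an action function, namely a primitive of $f^*\lambda-\lambda$, which is an integral of winding numbers. For a homeomorphism this integral may diverge everywhere. We truncate the winding numbers, and show that the result obeys the usual transformation rules up to an error that tends to zero uniformly.
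\item These truncated actions compare $\alpha$ with a primitive on $h(\Sigma)$ along long characteristics. Averaging then gives a contact form.
\end{enumerate}
Gambaudo and Ghys \cite{GG97} used winding numbers to prove the topological invariance of the Calabi invariant; see \cite{Be20} for their relation to the action. Edtmair and Seyfaddini \cite{ES25} proved the topological invariance of helicity for nonsingular flows. Those invariants are averages over the whole space, whereas contact type requires an estimate along every orbit.

\begin{question}
Is the contact type property $C^0$-rigid in dimension at least six?
\end{question}

\section{Characteristic foliations on hypersurfaces}

This section collects what we need about characteristics in dimension four. Section \ref{SecLeaves} recalls the known rigidity results, and Section \ref{SecIntegrals} concerns first integrals.

\subsection{Local leaf spaces}\label{SecLeaves}

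Let $\Omega$ be the standard area form on $\C$. Each point of a hypersurface $\Sigma\subset M^4$ has a \textit{flow box}: a neighbourhood $V\cong D\times(0,1)$, with $D\subset\C$ an open disc, whose projection $\pi:V\to D$ satisfies $\pi^*\Omega=\omega|_V$. The fibres of $\pi$ are called plaques.

\begin{theorem}[{\cite{Op09}, \cite{HLS15}, \cite[Theorem 4 and Remark 1.2]{BO16}}]\label{ThmLeaves}
Let $h$ be a symplectic homeomorphism of $4$-manifolds which takes a smooth hypersurface $\Sigma$ to a smooth hypersurface. Then $h$ takes characteristics to characteristics, and the induced homeomorphisms between local spaces of plaques preserve area.
\end{theorem}

\subsection{First integrals}\label{SecIntegrals}

A \textit{first integral} of $\Sigma$ is a function which is constant along characteristics. The following observation is standard; see \cite{CV15}.

\begin{lemma}\label{LemStable}
If $\dim\Sigma=3$ and $\lambda$ is as in (ii), then $d\lambda=f\,\omega|_\Sigma$ for a smooth first integral $f$.
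\end{lemma}

\begin{proof}
The $2$-forms annihilating $X$ form a line bundle spanned by $\omega|_\Sigma$, which gives $f$. Differentiating yields $df\wedge\omega|_\Sigma=0$, that is, $df(X)=0$.
\end{proof}

\noindent We also need a version of the generic non-integrability theorem of Markus and Meyer \cite{MM74}, relative to the boundary. Let $A=(\R/\Z)\times[r_0,r_1]$ carry the form $dr\wedge d\vartheta$. Fix a smooth function $H_0(r)$ with $H_0'(r_0)$ and $H_0'(r_1)$ irrational. Let $\mathcal K$ be the Fr\'echet space of smooth functions $K(t,\vartheta,r)$ on $(\R/\Z)\times A$ which vanish to infinite order at $r=r_0$ and $r=r_1$. Denote by $P_K$ the time-one map of $H_0+K$.

\begin{lemma}\label{LemGeneric}
For a residual set of $K\in\mathcal K$, every smooth $P_K$-invariant function on $A$ is constant.
\end{lemma}

\begin{proof}
Let $G$ be a smooth function with compact support in the interior of $A$. Then $P_K\circ\varphi^1_G=P_{K'}$, where $K'=K+b(t)\,G\circ(\varphi^t_{H_0+K})^{-1}$ and $b$ is a fixed function supported in $(0,1)$ with integral $1$. Moreover $K'\to K$ as $G\to0$. So we may perturb $P_K$ by composing with such maps.

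Fix a countable basis of open sets $B$ for the interior of $A$. Let $\mathcal G_B$ be the open set of those $K$ for which $P_K$ has a non-degenerate periodic point in $B$. The set $\mathcal K\setminus\partial\mathcal G_B$ is open and dense. Take $K$ in all of these sets, write $P=P_K$, and suppose that $u$ is a non-constant smooth invariant function.

The map $P$ is an irrational rotation on each boundary circle, so $u$ takes at most two values on $\partial A$. Choose a different value $c$ of $u$ which is regular. Pick a circle $C\subset u^{-1}(c)$, a point $x\in C$, and a basic set $B\ni x$ on which $du\ne0$. Since $du$ vanishes at every non-degenerate periodic point, $K\notin\mathcal G_B$. We reach a contradiction by showing that $K\in\overline{\mathcal G_B}$.

Let $G=\beta(u)$, where $\beta$ is supported near $c$ and $\beta'(c)=1$. The flow of $G$ commutes with $P$ and acts transitively on $C$. Some iterate $P^m$ preserves $C$, and hence agrees on $C$ with $\varphi_G^\tau$ for some $\tau$. Then $(P\circ\varphi_G^\varepsilon)^m=\varphi_G^{\tau+m\varepsilon}$ on $C$. Thus $x$ is periodic for $P\circ\varphi^\varepsilon_G$, for arbitrarily small $\varepsilon$. Now compose with the time-one map of a small Hamiltonian which is quadratic at $x$ and whose support misses the rest of the orbit. This multiplies the derivative of the return map by an arbitrary element of $SL(2,\R)$ near the identity, so we can make $x$ non-degenerate.
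\end{proof}

\section{$C^0$-Flexibility of Ellipsoids}

We state our main construction in Section \ref{SecSetup} and derive Theorem \ref{ThmEllipsoid} from it in Section \ref{SecEllipsoid}. The construction itself is carried out in Section \ref{SecConstruction}.

\subsection{Setup and Main Proposition}\label{SecSetup}

We work on $\T^n(\theta)\times\R^n(I)$, where $\T^n=\R^n/\Z^n$ and $\omega=\sum dI_i\wedge d\theta_i$. Hamilton's equations read $\dot\theta=\partial_IK$, $\dot I=-\partial_\theta K$. Fix $c\in\R$ and a vector $\nu\in\R^n$ with $\nu_1/\nu_2$ Liouville, and set
\[
H=\ip{\nu}{I},\qquad S=\{H=c\},\qquad v=\frac{(\nu_2,-\nu_1,0,\dots,0)}{\sqrt{\nu_1^2+\nu_2^2}}.
\]
The flow of $H$ translates $\theta$ by $t\nu$. Its orbit closures are the orbits of the torus $\T_\nu=\overline{\R\nu}\subset\T^n$. The vector $v$, viewed as a direction in $I$, is tangent to $S$.

\begin{prop}\label{PropFlex}
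Let $\chi\in C_c^\infty(\R^n)$ be a non-negative function of $I$. There is a homeomorphism $h$ of $\T^n\times\R^n$ with the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item $h$ is a uniform limit of Hamiltonian diffeomorphisms generated by functions supported in $\T^n\times\supp\chi$, and it is a smooth symplectic embedding away from $S$.
\item $H'=H\circ h^{-1}$ is smooth and as $C^\infty$-close to $H$ as we wish. The map $h$ conjugates the flow of $H$ to the flow of $H'$.
\item Let $u$ be a $C^2$ function such that $u\circ h$ is constant along each orbit of $H$ in $S\cap\{\chi>0\}$. Then $u\circ h$ is also constant along each segment $t\mapsto(\theta,I+tv)$ contained in $S\cap\{\chi>0\}$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{ThmEllipsoid}}\label{SecEllipsoid}

Use the coordinates $I_i=\pi|z_i|^2$ and $\theta_i=\arg z_i/2\pi$ on $(\C^*)^n$. Put $\nu_i=1/a_i$ and $c=1$, so that $E=\{H\le1\}$. Choose $\chi$ supported in the open positive orthant and positive at some point of $\{H=1\}$. Extend the homeomorphism $h$ of Proposition \ref{PropFlex} by the identity to $\C^n$. By (F2), $H'$ is $C^\infty$-close to the positive definite quadratic form $H$. Hence $h(E)=\{H'\le1\}$ is smooth and strictly convex, and $h$ takes characteristics of $\partial E$ to characteristics of $h(\partial E)$.

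Suppose that a $C^2$-diffeomorphism $\psi:\partial E\to h(\partial E)$ preserves the characteristic foliations. Let $x$ and $y$ be the endpoints of a non-trivial segment as in (F3). They have different actions $I$, so they lie in different $\T_\nu$-orbits. The homeomorphism $\psi^{-1}\circ h$ of $\partial E$ permutes the closures of the characteristics, which are the $\T_\nu$-orbits. Therefore $\psi^{-1}h(x)$ and $\psi^{-1}h(y)$ also lie in different orbits.

Averaging over $\T_\nu$, we find a smooth invariant function $u_0$ on $\partial E$ which separates these two points. Extend $u_0\circ\psi^{-1}$ to a $C^2$ function $u$ on $\C^n$. Then $u\circ h$ is constant along the orbits of $H$ in $\partial E$, while $u(h(x))\ne u(h(y))$. This contradicts (F3). \qed

\subsection{Proof of Proposition \ref{PropFlex}}\label{SecConstruction}

The building block moves points by about $\varepsilon$ in a direction close to $v$, with a sign that oscillates rapidly in $\theta$. For $k\in\Z^n\setminus\{0\}$ we write $\hat k=k/|k|$.

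\begin{lemma}\label{LemBlock}
Let $a\in C_c^\infty(\R^n)$ be a function of $I$. There are constants $C(a)\ge1$ and $C(a,m)$ such that, for all $0<\varepsilon\le1$ and $k\in\Z^n\setminus\{0\}$, the time-one map $g$ of
\[
K(\theta,I)=-\frac{\varepsilon}{2\pi|k|}\,a(I)\sin2\pi\ip k\theta
\]
satisfies:
\begin{enumerate}[label=(\alph*)]
\item $d_{C^0}(g,\Id)\le C(a)\varepsilon$;
\item if $\ip k\theta\equiv0$, respectively $\ip k\theta\equiv\frac12$, modulo $1$, then $g(\theta,I)$ is within $C(a)\varepsilon^2$ of $(\theta,I+\varepsilon a(I)\hat k)$, respectively $(\theta,I-\varepsilon a(I)\hat k)$;
\item $\|H\circ g^{-1}-H\|_{C^m}\le C(a,m)\,|\ip k\nu|\,|k|^m$ for every $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\phi=\ip k\theta$, the equations of motion are
\[
\dot\theta=-\frac{\varepsilon\sin2\pi\phi}{2\pi|k|}\nabla a(I),\qquad
\dot I=\varepsilon a(I)\cos(2\pi\phi)\,\hat k,\qquad
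\dot\phi=-\frac{\varepsilon\sin2\pi\phi}{2\pi}\ip{\hat k}{\nabla a(I)}.
\]
The first two give (a). If $\phi\in\{0,\frac12\}$, then $\phi$ and $\theta$ stay constant and $\dot I=\pm\varepsilon a(I)\hat k$, which gives (b).

The last two equations form a closed system in $(\phi,I)$. It is compactly supported, and depends on $\varepsilon$ and $k$ only through the parameter $(\varepsilon,\hat k)\in[0,1]\times S^{n-1}$, smoothly. Hence the $I$-component of $g^{-1}$ is $I+\varrho(\phi,I)\hat k$, where $\varrho$ is bounded in each $C^m$ independently of $\varepsilon$ and $k$. Thus $H\circ g^{-1}-H=\ip{\hat k}\nu\,\varrho(\ip k\theta,I)$, and (c) follows.
\end{proof}

\noindent Fix a smooth function $\beta$ supported in $[-1,1]$ with $\beta(0)=1$. Set $a_j=\chi\cdot\beta(j(H-c))$ and $C_j=C(a_j)$. Then $a_j=\chi$ on $S$, and the supports of the $a_j$ shrink to $S$. Fix also an integer $m_0$ and a number $0<\varepsilon_0<1$.

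We define inductively $G_0=\Id$ and $G_j=G_{j-1}\circ g_j$, where $g_j$ is given by Lemma \ref{LemBlock} with data $(a_j,\varepsilon_j,k_j)$. Suppose that $G_{j-1}$ is known. Let $L_j\ge1$ be a Lipschitz constant for $G_{j-1}$ which also satisfies $\|u\circ G_{j-1}\|_{C^2}\le L_j\|u\|_{C^2}$ for all $u$. Choose first $\varepsilon_j>0$, and then $k_j\in\Z^2\times\{0\}$, such that:
\begin{enumerate}[label=$(\mathcal I\arabic*)$]
\item $L_jC_j\varepsilon_j\le\varepsilon_{j-1}^2/2$;
\item $|k_j|\ge\varepsilon_j^{-2}$ and $|\hat k_j-v|\le\varepsilon_j$;
\item $\|(H\circ g_j^{-1}-H)\circ G_{j-1}^{-1}\|_{C^{m_0+j}}\le\varepsilon_j$.
\end{enumerate}
Such a $k_j$ exists. Indeed, the Liouville condition provides vectors $k=\pm(q,-p,0,\dots,0)$ with $|k|\to\infty$, $\hat k\to v$, and $|\ip k\nu|\,|k|^m\to0$ for every $m$. Since $G_{j-1}$ is fixed, $(\mathcal I3)$ then follows from Lemma \ref{LemBlock}(c).

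\medskip
\noindent\textbf{Convergence.} By $(\mathcal I1)$ we have $\varepsilon_j\le\varepsilon_{j-1}/2$, and both $d_{C^0}(G_j,G_{j-1})$ and $d_{C^0}(G_j^{-1},G_{j-1}^{-1})$ are at most $\varepsilon_{j-1}^2/2$. So $G_j$ and $G_j^{-1}$ converge uniformly to a homeomorphism $h$ and its inverse, with
\begin{equation}\label{EqTail}
d_{C^0}(h,G_j)\le\varepsilon_j^2.
\end{equation}
Near a point outside $S$, all but finitely many $g_j$ are the identity, so $h=G_j$ there for large $j$. This proves (F1).

The function in $(\mathcal I3)$ equals $H\circ G_j^{-1}-H\circ G_{j-1}^{-1}$. Therefore $H\circ G_j^{-1}\to H'$ in $C^\infty$, and $\|H'-H\|_{C^{m_0}}\le\varepsilon_0$. Each $G_j$ conjugates the flow of $H$ to that of $H\circ G_j^{-1}$. Passing to the limit proves (F2).

\medskip
\noindent\textbf{First integrals.} Let $u$ be as in (F3). Only its values on $\T^n\times\supp\chi$ matter, so we may assume that it has compact support. Put $U=u\circ h$ and $u_j=u\circ G_j$. The implied constants below depend only on $u$, $\chi$ and $\nu$.

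Let $x=(\theta,I)\in S$ with $\chi(I)>0$. Since $\nu_1/\nu_2$ is irrational, the Lie algebra of $\T_\nu$ projects onto the first two coordinates. It therefore contains a vector $w$ with $\ip{k_j}w=1$ and $|w|=O(1/|k_j|)$. Moving $\theta$ along $w$, we find $\theta^\pm\in\theta+\T_\nu$ with
\[
\ip{k_j}{\theta^+}\equiv0,\qquad\ip{k_j}{\theta^-}\equiv\tfrac12,\qquad|\theta^\pm-\theta|=O(\varepsilon_j^2).
\]
By continuity $U$ is constant on orbit closures, so $U(\theta^\pm,I)=U(x)$. Lemma \ref{LemBlock}(b) and $(\mathcal I2)$ give
\[
g_j(\theta^\pm,I)=(\theta,\,I\pm\varepsilon_j\chi(I)v)+O(C_j\varepsilon_j^2).
\]
This point is at distance $O(\varepsilon_j)$ from $x$, because $C_j\varepsilon_j\le1$. Using \eqref{EqTail} and Taylor's formula for $u_{j-1}$, we obtain
\begin{align*}
U(x)&=u_{j-1}\big(g_j(\theta^\pm,I)\big)+O(\varepsilon_j^2)\\
&=u_{j-1}(x)\pm\varepsilon_j\chi(I)\,\partial_vu_{j-1}(x)+O(L_jC_j\varepsilon_j^2).
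\end{align*}
Subtracting the two identities and applying $(\mathcal I1)$ yields
\[
\chi(I)\,\partial_vu_{j-1}(x)=O(L_jC_j\varepsilon_j)=O(\varepsilon_{j-1}^2).
\]
Thus $\partial_vu_{j-1}\to0$ uniformly on compact subsets of $S\cap\{\chi>0\}$. Since $u_{j-1}\to U$ uniformly, (F3) follows. \qed

\section{$C^0$-Flexibility of Stable Hypersurfaces}

Here we prove Theorem \ref{ThmStable}. We build a hypersurface whose smooth first integrals can vary only over finitely many linear pieces. This is enough freedom to stabilize it, and Proposition \ref{PropFlex} takes that freedom away.

\subsection{The stable hypersurface}

Start with the U-shaped polygon
\[
\big([0,3]\times[0,2]\big)\setminus\big((1,2)\times(1,2]\big)\subset\R^2(I),
\]
and rotate it through an angle whose tangent is Liouville. Let $n_1,\dots,n_8$ be the outward unit normals of its sides in cyclic order. Consecutive normals are orthogonal, and each has a Liouville slope. Rounding the corners gives a smooth embedded curve $\Gamma$. It consists of closed straight edges $e_i$ and of corner arcs $c_i$ joining $e_i$ to $e_{i+1}$. We arrange that the normal along $c_i$ stays in the positive cone spanned by $n_i$ and $n_{i+1}$.

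On $\Sigma_0=\T^2\times\Gamma$ the characteristics are linear flows on the tori $\T^2\times\{p\}$. We orient them by the outward normal to $\Gamma$ at $p$. After rescaling and translating $\Gamma$, a neighbourhood of $\Sigma_0$ embeds in any Darboux ball, through the coordinates of Section \ref{SecEllipsoid}. So it suffices to work in such a neighbourhood.

We now perturb the corners. For each $i$, pick a primitive $m\in\Z^2$ which pairs positively with all normals along $c_i$. After a change of basis in $GL(2,\Z)$ we have $\theta=(\vartheta,t)$ and $I=(r,s)$, with $t=\ip m\theta$. The arc $c_i$ becomes a graph $s=-H_0(r)$ over an interval $[r_0,r_1]$, with $H_0'$ irrational at both ends. Replace $\T^2\times c_i$ by
\[
\{\,s=-H_0(r)-K(t,\vartheta,r),\ r_0\le r\le r_1\,\},
\]
where $K$ is a $C^\infty$-small function from the residual set of Lemma \ref{LemGeneric}. The return map of this piece to $\{t=0\}$ is $P_K$, so all its smooth first integrals are constant. Doing this at every corner gives a smooth hypersurface $\Sigma$ close to $\Sigma_0$.

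\begin{claim}\label{ClaimStable}
The hypersurface $\Sigma$ is stable.
\end{claim}

\begin{proof}
On the $i$-th corner piece put $\lambda=\ip{n_i+n_{i+1}}{d\theta}$. This form is closed. It is positive on the characteristics of $\T^2\times c_i$, hence also after the small perturbation.

Let $\rho$ be a coordinate on $e_i$, and put $\lambda=\ip{n_i+\ell(\rho)}{d\theta}$ on $\T^2\times e_i$. Here $\ell(\rho)$ is orthogonal to $n_i$, equals $n_{i-1}$ near one end, and equals $n_{i+1}$ near the other. On this piece $X=\ip{n_i}{\partial_\theta}$, so $\lambda(X)=1$ and $\iota_Xd\lambda=-\ip{\ell'}{n_i}\,d\rho=0$. The pieces fit together smoothly.
\end{proof}

\subsection{The non-stable image}

Choose disjoint thin closed rectangles $R_i\subset\R^2$ with midlines $e_i$, such that $\Sigma\cap(\T^2\times R_i)=\T^2\times e_i$. Apply Proposition \ref{PropFlex} with $\nu=n_i$, with the level $S$ containing $\T^2\times e_i$, and with $\chi$ positive exactly on the interior of $R_i$. Let $h$ be the composition of the eight resulting homeomorphisms, and put $\Sigma'=h(\Sigma)$.

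By (F2), the image of $\T^2\times e_i$ is the graph of a small smooth function over $\T^2\times e_i$, vanishing to infinite order at the ends. The corner pieces are unchanged. So $\Sigma'$ is a smooth hypersurface close to $\Sigma_0$. For each endpoint $p$ of $e_i$ it contains the torus $\T^2\times\{p\}$, on which the characteristics are still directed by $n_i$.

\begin{claim}\label{ClaimUnstable}
The hypersurface $\Sigma'$ is not stable.
\end{claim}

\begin{proof}
Let $f$ be a smooth first integral of $\Sigma'$. It is constant on each corner piece. On $\T^2\times e_i$, the function $f\circ h$ is independent of $\theta$, because the flow is minimal on each torus. By (F3) and continuity it is also constant along $e_i$. Hence $f$ is constant on $\Sigma'$.

Suppose now that $\lambda$ stabilizes $\Sigma'$, with $\lambda(X)>0$. By Lemma \ref{LemStable}, $d\lambda=\kappa\,\omega|_{\Sigma'}$ for a constant $\kappa$, so $\lambda-\kappa\ip I{d\theta}$ is closed. Its restrictions to the tori $\T^2\times\{p\}$ are all cohomologous to $\ip\ell{d\theta}$ for a single $\ell\in\R^2$. Averaging $\lambda(X)$ over the torus above an endpoint $p_i$ of $e_i$ gives
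\[
\ip{\kappa p_i+\ell}{n_i}>0\qquad(i=1,\dots,8).
\]
We read these inequalities in the coordinates of the polygon before rotation. Its sides at abscissae $3$ and $0$ have normals $(1,0)$ and $(-1,0)$, and adding their inequalities gives $3\kappa>0$. Its sides at abscissae $1$ and $2$ have normals $(1,0)$ and $(-1,0)$, and adding their inequalities gives $-\kappa>0$. This is a contradiction.
\end{proof}

\begin{rem}
If $N$ is a closed symplectic manifold, then $\Sigma\times N$ is stable exactly when $\Sigma$ is, since stabilizing forms can be pulled back or restricted. Taking $h\times\Id$ gives examples in every dimension $2n\ge4$.
\end{rem}

\section{Regularized actions}

This section constructs a substitute for the action function of an area-preserving homeomorphism. Throughout, $D\subset\C$ is an open disc and $f:D\to\C$ is a topological embedding which preserves area and orientation.

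Since $f$ preserves orientation, the circle-valued function $\arg(f(x)-f(z))-\arg(x-z)$ has a continuous real lift $w_f(x,z)$ on the complement of the diagonal in $D\times D$. For a continuous compactly supported function $\rho$, set
\[
\lambda_\rho=\frac1{2\pi}\int\rho(z)\,d_x\arg(x-z)\,dz,
\]
where $dz$ denotes area. This $1$-form is the conjugate differential of the Newtonian potential of $\rho$. On any open set where $\rho=1$, it is a smooth primitive of $\Omega$. We write $f_*\rho=\rho\circ f^{-1}$, extended by zero.

If $f$ is smooth, then $w_f$ is bounded near each point of the diagonal. For $\rho\in C_c(D)$, differentiation under the integral gives
\begin{equation}\label{EqSmoothAction}
dF_{f,\rho}=f^*\lambda_{f_*\rho}-\lambda_\rho,\qquad\text{where}\quad F_{f,\rho}(x)=\frac1{2\pi}\int\rho(z)\,w_f(x,z)\,dz.
\end{equation}
For general $f$, let $\tau_R(s)=\max(-R,\min(s,R))$ and put
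\[
F^R_{f,\rho}(x)=\frac1{2\pi}\int\rho(z)\,\tau_R(w_f(x,z))\,dz.
\]
This function is continuous by dominated convergence.

\begin{lemma}\label{LemTruncation}
Let $b(x,z)$ be bounded and measurable. As $R\to\infty$,
\[
\int\rho(z)\big(\tau_R(w_f+b)-\tau_R(w_f)\big)(x,z)\,dz\longrightarrow\int\rho(z)\,b(x,z)\,dz,
\]
uniformly for $x$ in compact subsets of $D$.
\end{lemma}

\begin{proof}
The difference $\tau_R(w_f+b)-\tau_R(w_f)$ is bounded by $|b|$, and it equals $b$ unless $|w_f|>R-\sup|b|$. The function $w_f$ is bounded on compact sets disjoint from the diagonal. So the exceptional $z\in\supp\rho$ lie in a disc around $x$ whose radius tends to zero uniformly.
\end{proof}

\begin{defn}
Let $O\subset D$ be open, and let $\lambda$ and $\lambda'$ be smooth primitives of $\Omega$ on $O$ and $f(O)$. A family $(F^R)_{R>0}$ of continuous functions on $O$ is a \textit{regularized action} of $(f,\lambda,\lambda')$ if each $x_0\in O$ has a neighbourhood on which, uniformly as $R\to\infty$,
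\begin{equation}\label{EqRegularized}
F^R=F^R_{f,\rho}+a'\circ f-a+o(1).
\end{equation}
Here $\rho\in C_c(D)$ equals $1$ near $x_0$, and $a,a'$ are smooth functions, independent of $R$, with $da=\lambda-\lambda_\rho$ and $da'=\lambda'-\lambda_{f_*\rho}$.
\end{defn}

\begin{prop}\label{PropAction}
Regularized actions have the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item They exist whenever $O$ is a disc with compact closure in $D$.
\item If \eqref{EqRegularized} holds near $x_0$ for one choice of $\rho$ and of the lift $w_f$, then it holds for every choice. In particular, two regularized actions of $(f,\lambda,\lambda')$ differ by a family which converges locally uniformly to a locally constant function.
\item The notion is invariant under smooth local changes of coordinates preserving $\Omega$, in the source and in the target.
\item Replacing $\lambda,\lambda'$ by $\lambda+db,\lambda'+db'$ replaces $F^R$ by $F^R+b'\circ f-b$.
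\end{enumerate}
\end{prop}

\begin{proof}
For (A1), take $\rho=1$ near $\overline O$. The functions $a$ and $a'$ exist because $O$ and $f(O)$ are simply connected. Property (A4) is immediate from the definition.

We turn to (A2). By Lemma \ref{LemTruncation}, changing the lift changes $F^R_{f,\rho}$ by a constant plus $o(1)$. Next let $\rho_1,\rho_2$ equal $1$ near $x_0$, and put $\eta=\rho_1-\rho_2$. For $x$ near $x_0$ and $z\in\supp\eta$, the function $w_f(x,z)$ is bounded, so the truncation has no effect for large $R$. Moreover, by continuity in $x$,
\[
w_f(x,z)=w_f(x_0,z)+A'(f(x),f(z))-A(x,z).
\]
Here $A(x,z)$ is the branch of $\arg(x-z)-\arg(x_0-z)$ vanishing at $x=x_0$, and $A'$ is defined in the same way at $f(x_0)$. Integrate against $\eta$, and use that $f$ preserves area. For large $R$ we get
\[
F^R_{f,\rho_1}-F^R_{f,\rho_2}=b'\circ f-b+\mathrm{const}
\]
near $x_0$, where $b,b'$ are smooth, $db=\lambda_\eta$ and $db'=\lambda_{f_*\eta}$. Thus \eqref{EqRegularized} for $\rho_1$ is equivalent to \eqref{EqRegularized} for $\rho_2$. For a fixed $\rho$, the functions $a,a'$ are locally unique up to constants. This proves (A2).

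For (A3), let $\tilde f=g'\circ f\circ g^{-1}$, where $g,g'$ are smooth and preserve $\Omega$. By (A2) we may shrink all the discs and the support of $\rho$. For suitable lifts,
\[
w_{\tilde f}(g(x),g(z))=w_f(x,z)+w_{g'}(f(x),f(z))-w_g(x,z),
\]
and the last two terms are bounded. Lemma \ref{LemTruncation} gives
\[
F^R_{\tilde f,g_*\rho}\circ g=F^R_{f,\rho}+F_{g',f_*\rho}\circ f-F_{g,\rho}+o(1).
\]
Suppose that $\tilde F^R$ satisfies \eqref{EqRegularized} for $(\tilde f,\tilde\lambda,\tilde\lambda')$, with cutoff $g_*\rho$ and functions $\tilde a,\tilde a'$. Then $\tilde F^R\circ g=F^R_{f,\rho}+a'\circ f-a+o(1)$, where
\[
a=\tilde a\circ g+F_{g,\rho},\qquad a'=\tilde a'\circ g'+F_{g',f_*\rho}.
\]
By \eqref{EqSmoothAction}, $da=g^*\tilde\lambda-\lambda_\rho$ and $da'=g'^*\tilde\lambda'-\lambda_{f_*\rho}$. So $\tilde F^R\circ g$ is a regularized action of $(f,g^*\tilde\lambda,g'^*\tilde\lambda')$.
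\end{proof}

\section{$C^0$-Rigidity of Contact Type}

We now glue the regularized actions of the transverse maps. The argument uses only the conclusion of Theorem \ref{ThmLeaves}, and it can be applied to each component of $\Sigma$ separately.

\begin{prop}\label{PropContact}
Let $\Sigma,\Sigma'$ be closed connected hypersurfaces in symplectic $4$-manifolds, with restricted forms $\sigma,\sigma'$. Let $h:\Sigma\to\Sigma'$ be a homeomorphism which preserves the characteristic foliations and the transverse area. If $\sigma=d\alpha$ for a contact form $\alpha$, then $\sigma'$ has a contact primitive for which corresponding closed Reeb orbits have equal periods.
\end{prop}

\noindent The statement is unaffected by replacing $\sigma'$ with $-\sigma'$, so we assume that $h$ preserves the transverse orientation. Let $X$ be the Reeb field of $\alpha$. Choose a smooth vector field $X'$ which directs $\mathcal F_{\Sigma'}$ with the orientation induced by $h$. The main point is the following estimate.

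\begin{lemma}\label{LemCompare}
There is a smooth primitive $\alpha'$ of $\sigma'$ with the following property. For every $\delta>0$ there is $C_\delta$ such that every orbit segment $\gamma$ of $X$ of duration $T$ satisfies
\[
\Big|\int_{h(\gamma)}\alpha'-T\Big|\le\delta T+C_\delta.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PropContact}]
By compactness, the images of $X$-orbit segments of duration at most $1$ have bounded $X'$-duration. Hence a long orbit segment of $X'$ is the image of a long orbit segment of $X$, uniformly. Lemma \ref{LemCompare} with $\delta=1/2$ then gives $T'>0$ such that $\alpha'$ has positive integral over every $X'$-orbit segment of duration $T'$.

The flow $\varphi^t$ of $X'$ preserves $\sigma'$. Therefore
\[
\alpha''=\frac1{T'}\int_0^{T'}(\varphi^t)^*\alpha'\,dt
\]
is a primitive of $\sigma'$ with $\alpha''(X')>0$, that is, a contact primitive.

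Let $\gamma$ be a closed Reeb orbit of period $T$. Apply Lemma \ref{LemCompare} to its $m$-fold cover and divide by $m$. Letting $m\to\infty$ and then $\delta\to0$ gives $\int_{h(\gamma)}\alpha'=T$. Finally, $\alpha'$ and $\alpha''$ have the same integral over every closed characteristic.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemCompare}]
Cover $\Sigma$ by finitely many small flow boxes $\pi_i:V_i\to D_i$. We require that $h(V_i)$ lie in a flow box of $\Sigma'$ with projection $\pi_i'$, and that $\pi_i'\circ h=f_i\circ\pi_i$ for an area-preserving embedding $f_i:D_i\to\C$. Choose discs $O_i\Subset D_i$ such that the sets $U_i=\pi_i^{-1}(O_i)$ still cover $\Sigma$.

Fix a primitive $\lambda_0$ of $\Omega$, and put $\beta_i=\pi_i^*\lambda_0$ and $\beta_i'=\pi_i'^*\lambda_0$. These forms vanish along characteristics. Write $\alpha=\beta_i+du_i$ on $V_i$. By (A1), there is a regularized action $F_i^R$ of $(f_i,\lambda_0,\lambda_0)$ on $O_i$. Set
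\[
\Phi_i^R=F_i^R\circ\pi_i-u_i\quad\text{on }U_i.
\]

Near a point of $U_i\cap U_j$, the two projections on each side differ by a smooth change of coordinates preserving $\Omega$. Locally we can thus write $\beta_i-\beta_j=db$ and $\beta_i'-\beta_j'=db'$, with $b,b'$ smooth and constant on plaques. By (A2)--(A4),
\[
F_i^R\circ\pi_i-F_j^R\circ\pi_j\longrightarrow b'\circ h-b+\mathrm{const}
\]
locally uniformly. Since $u_i-u_j=-b+\mathrm{const}$, it follows that
\[
\Phi_i^R-\Phi_j^R\longrightarrow G_{ij}\circ h
\]
locally uniformly on $U_i\cap U_j$, where $G_{ij}$ is a smooth function on $h(U_i\cap U_j)$ with $dG_{ij}=\beta_i'-\beta_j'$.

Being limits of differences, these functions satisfy $G_{ij}+G_{jk}=G_{ik}$. A partition of unity on $\Sigma'$ therefore gives smooth functions $v_i$ on $h(U_i)$ with $G_{ij}=v_j-v_i$. The forms $\beta_i'+dv_i$ agree on overlaps, and they define a global primitive $\alpha'$ of $\sigma'$.

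Put $\Psi_i^R=\Phi_i^R+v_i\circ h$. Then $\Psi_i^R-\Psi_j^R\to0$ locally uniformly on overlaps. Let $\gamma\subset U_i$ be an orbit segment from $p$ to $q$. The function $F_i^R\circ\pi_i$ is constant along $\gamma$, so for every $R$,
\begin{equation}\label{EqTelescope}
\int_{h(\gamma)}\alpha'-\int_\gamma\alpha=\Psi_i^R(q)-\Psi_i^R(p).
\end{equation}

Choose compact sets $K_i\subset U_i$ whose interiors cover $\Sigma$. Choose $\tau>0$ such that every orbit segment of duration at most $\tau$ lies in some $K_i$. Let
\[
\delta_R=\max_{i,j}\ \sup_{K_i\cap K_j}|\Psi_i^R-\Psi_j^R|,\qquad M_R=\max_i\ \sup_{K_i}|\Psi_i^R|.
\]
Then $M_R<\infty$ for each $R$, and $\delta_R\to0$. Cut an orbit segment $\gamma$ of duration $T$ into at most $T/\tau+1$ pieces of duration at most $\tau$, and add the identities \eqref{EqTelescope}. Each interior cut point contributes at most $\delta_R$, and each endpoint at most $M_R$. Since $\int_\gamma\alpha=T$, we obtain
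\[
\Big|\int_{h(\gamma)}\alpha'-T\Big|\le\frac{\delta_R}{\tau}\,T+2M_R.
\]
It remains to take $R$ so large that $\delta_R\le\delta\tau$.
\end{proof}

\end{document}
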